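\documentclass[11pt,a4paper]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ann}{\mathbb{A}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\av}[1]{\langle #1\rangle}

\title{Breakdown of resonant tori in the H\'enon--Heiles system:
Nonexistence of the third integral}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The H\'enon--Heiles system describes a particle in a planar cubic potential well with
the symmetries of an equilateral triangle. The bottom of the well is an elliptic
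equilibrium in $1:1$ resonance. There the system has a formal first integral independent
of the energy, known as the third integral, whose truncations agree very well with the
numerical orbits of low energy. The known proofs of non-integrability use orbits, real or
complex, which travel far from the equilibrium, and they do not decide whether this
series converges. We show that it diverges, and that it is not even the Taylor series of
a smooth first integral. We also show that, with at most countably many exceptions, no
bounded energy level below the escape energy carries a nonconstant real-analytic first
integral. The proofs use no numerical computation.
\end{abstract}

\tableofcontents

\section{Introduction and main results}\label{sec:intro}

The H\'enon--Heiles system \cite{HH64} is a model for the motion of a star in the
meridian plane of an axially symmetric galaxy. It is defined by the Hamiltonian
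\begin{equation}\label{def:H}
H=\frac{p_x^2+p_y^2}{2}+V(x,y),\qquad
V(x,y)=\frac{x^2+y^2}{2}+x^2y-\frac{y^3}{3}.
\end{equation}
The potential has a local minimum at the origin and three saddles, at the height $1/6$,
which are the vertices of an equilateral triangle. For $0<E<1/6$, the part of $\{H=E\}$
which lies over this triangle is a three-dimensional sphere. We denote it by $S_E$.

The model was designed to test whether a star has a \emph{third integral} of motion
\cite{Con60}, in addition to its energy and its angular momentum about the galactic axis.
In terms of \eqref{def:H}, this means a first integral independent of $H$. The
experiments in \cite{HH64} showed large chaotic regions for $E$ close to $1/6$, but an
apparently perfect foliation by invariant tori for small $E$.

Gustavson \cite{Gus66} explained the second observation by means of a normal form. Let
$H_2$ be the quadratic part of $H$. There is a formal symplectic change of variables
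$\Phi$, tangent to the identity, such that
\begin{equation}\label{eq:normalform}
H\circ\Phi=H_2-\frac{5}{12}H_2^2+\frac{7}{12}(xp_y-yp_x)^2+\dots
\end{equation}
Poisson commutes with $H_2$. Then $I=H_2\circ\Phi^{-1}$ is a formal first integral. It is
not a power series in $H$, because \eqref{eq:normalform} is not a power series in $H_2$.

One expects $I$ to diverge, since divergence is typical at elliptic equilibria (see
\cite{Sie54,PM03,Kri22}). However, generic results give no information on a prescribed
Hamiltonian. For \eqref{def:H}, the following is known (see \cite{CPR79} for the early
work).
\begin{itemize}
\item There is no additional integral which is entire or meromorphic in $\mathbb{C}^4$
\cite{Zig83,Ito85,Mor99}. The proofs use the monodromy of complex orbits along loops
which do not stay near the origin.
\item Real obstructions come from orbits homoclinic to the saddles
\cite{GR94,Zig97}, and Arioli and Zgliczy\'nski \cite{AZ01,AZ03} gave computer assisted
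proofs of symbolic dynamics. These results concern energies close to $1/6$.
\item At low energy there are nondegenerate periodic orbits, along which the differential
of any first integral is parallel to $dH$ \cite{LJ11}. This is compatible with an
analytic integral which is independent of $H$ almost everywhere.
\end{itemize}
None of these results excludes an analytic integral near the origin. Indeed, chaotic and
integrable regions can coexist in an analytic conservative system \cite{Ber21}.
Perturbation theory does not exclude it either, because the relevant effects are
exponentially small as $E\to0$ (see \cite{Sim80}). To the best of our knowledge, the
question has remained open. Our first theorem answers it.

\begin{theorem}\label{thm:local}
Let $F$ be a first integral of \eqref{def:H} in a neighborhood of the origin of $\R^4$.
\begin{enumerate}
\item If $F$ is real-analytic, or a quotient of real-analytic functions, then
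$dF\wedge dH\equiv0$ near the origin.
\item If $F$ is of class $C^\infty$, then its Taylor series at the origin is a formal
power series in $H$.
\end{enumerate}
\end{theorem}

If $\Phi$ were convergent, so would be $I$. Hence we obtain at once the following.

\begin{corollary}
Gustavson's integral $I$ and every normalizing transformation $\Phi$ diverge. Moreover,
$I$ is not the Taylor series of any $C^\infty$ first integral.
\end{corollary}

The second theorem deals with a single energy level. It covers the whole range of bounded
motions, and it assumes nothing on the dependence of the integral on the energy.

\begin{theorem}\label{thm:levels}
There is an at most countable set $\EE$ such that, for $E\in(0,1/6)\setminus\EE$, every
real-analytic function on $S_E$ which is invariant under the flow is constant.
\end{theorem}

In particular, for \emph{every} $E\in(0,1/6)$, a real-analytic first integral in a
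connected neighborhood of $S_E$ in $\R^4$ satisfies $dF\wedge dH\equiv0$.

The proofs start from Poincar\'e's observation \cite{Poi92} that a first integral
produces resonant tori filled with periodic orbits. We do not try to measure how these
tori break. Instead, we note that they would trace an analytic curve in the plane of
velocities at the center of the well. Such a curve cannot stop, by the parity property of
real-analytic sets (see \cite{Sul71}), and we show that it has nowhere to go. Analytic
continuation of tori of periodic orbits was used by Arnaud, Massetti and Sorrentino
\cite{AMS23} and by Fierobe and Sorrentino \cite{FS24} for families of twist maps. We do
not use a twist condition, and our continuation goes beyond the escape energy, where there
is no globally defined return map.

\begin{remark}
We do not prove that the flow has positive topological entropy at low energy, nor that
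$\EE$ can be taken empty. Note also that the divergence we obtain is that of $\Phi$ and
$I$. We make no claim about the series \eqref{eq:normalform} itself.
\end{remark}

In Section~\ref{sec:setting} we introduce suitable coordinates and an equation, which we
call the closing equation, for the periodic orbits through the center of the well.
Section~\ref{sec:strategy} reduces Theorems~\ref{thm:local} and~\ref{thm:levels} to two
statements about this equation, Theorems~\ref{thm:parity} and~\ref{thm:forced}. They are
proven in Sections~\ref{sec:parity} and~\ref{sec:forced}, respectively.
Appendix~\ref{app:rotation} contains the analysis of a rotation number.

\section{The rectilinear orbits and the closing equation}\label{sec:setting}

The three symmetry axes of $V$ are the zero sets of the linear functions
\[
u=\frac{2x}{\sqrt3},\qquad v=y-\frac{x}{\sqrt3},\qquad w=u+v .
\]
The equations of motion $\ddot x=-x-2xy$, $\ddot y=y^2-y-x^2$ take the form
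\begin{equation}\label{eq:hill}
\ddot u+q_1u=0,\qquad \ddot v+q_2v=0,\qquad \ddot w+q_3w=0,
\end{equation}
where
\[
q_1=1+u+2v=1+2y,\qquad q_2=1-2u-v,\qquad q_3=1+u-v .
\]
They are invariant under time reversal and under $(u,v)\mapsto(-v,-u)$. Moreover,
\begin{equation}\label{eq:sum}
q_1+q_2+q_3=3,\qquad
H=\frac{\dot u^2+\dot u\dot v+\dot v^2}{2}+\frac{1-q_1q_2q_3}{6}.
\end{equation}
The interior of the triangle is $\{q_1,q_2,q_3>0\}$. There $\log(q_1q_2q_3)$ is strictly
concave and has its maximum at the origin. Hence every ray from the origin of $\R^4$
meets $S_E$ exactly once, and transversally.

We use the polar (Pr\"ufer) coordinates
\[
(u,\dot u)=r(\sin\alpha,\cos\alpha),\qquad (v,\dot v)=s(\sin\beta,\cos\beta),
\]
in which
\begin{equation}\label{eq:polar}
\begin{aligned}
\dot\alpha&=\cos^2\alpha+q_1\sin^2\alpha, &\qquad
\dot r&=r(1-q_1)\sin\alpha\cos\alpha,\\
\dot\beta&=\cos^2\beta+q_2\sin^2\beta, &\qquad
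\dot s&=s(1-q_2)\sin\beta\cos\beta .
\end{aligned}
\end{equation}
We regard \eqref{eq:polar} as an analytic system for $(r,\alpha,s,\beta)\in\R^4$, so that
the angles make sense also when $r=0$ or $s=0$. The signs of $r$ and $s$ are preserved,
and each angle crosses the multiples of $\pi$ with speed one.

The plane $\Pi_1=\{u=\dot u=0\}$ is invariant. On it $v=y$ and
\begin{equation}\label{eq:rect}
\ddot y+y=y^2 .
\end{equation}
For $0<E<1/6$, the set $\Pi_1\cap S_E$ is a periodic orbit, which we call rectilinear.
Let $T(E)$ be its minimal period. Along this orbit, $\alpha$ is the polar angle of a
solution of the normal variational equation
\begin{equation}\label{eq:nve}
\ddot\xi+(1+2y(t))\xi=0 .
\end{equation}
We denote by $M_E$ the monodromy matrix of \eqref{eq:nve}, based at the point where $y=0$
and $\dot y>0$, and by
\[
\rho(E)=\lim_{N\to\infty}\frac{\alpha(NT(E))}{2\pi N}
\]
its rotation number. It is continuous in $E$, and it depends neither on the initial angle
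nor on the origin of time. By symmetry, the same description applies to the plane
$\Pi_2=\{v=\dot v=0\}$, with $-u$ in the role of $y$ and $\beta$ in the role of $\alpha$.

The next proposition is proven in Appendix~\ref{app:rotation}.

\begin{proposition}\label{prop:rho}
One has $\rho(E)>1$ for all $E\in(0,1/6)$, and $\rho(E)\to\infty$ as $E\to1/6$. Moreover,
there is $E_0>0$ such that, on $(0,E_0)$, the function $\rho$ is analytic, $\rho<3/2$ and
$\rho'>0$. Each value which $\rho$ takes on $(0,E_0)$ is taken only once on $(0,1/6)$.
\end{proposition}

We now consider the orbits which start at the center of the well. For $p=(a,b)\in\R^2$,
the \emph{orbit of $p$} is the solution of \eqref{eq:polar} with
\[
r(0)=a,\qquad s(0)=b,\qquad \alpha(0)=\beta(0)=0 .
\]
We identify $p$ with the point $u=v=0$, $(\dot u,\dot v)=(a,b)$ of the phase space. Its
energy is $h(p)=(a^2+ab+b^2)/2$. We work in the quadrant and on the arcs
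\[
Q=\{(a,b): a\ge0,\ b\ge0\},\qquad \gamma_E=\{p\in Q: h(p)=E\}.
\]
The edges $\{a=0\}$ and $\{b=0\}$ of $Q$ lie in $\Pi_1$ and $\Pi_2$, respectively.

Fix integers $m>n\ge1$. Let $\Omega$ be the set of $p\in\R^2$ for which $\beta$ reaches
the value $2\pi n$, and let $\tau(p)>0$ be the time at which it does so. This time is
unique. By the implicit function theorem, $\Omega$ is open and $\tau$ is analytic. We
define the analytic map $\Delta=(D,L):\Omega\to\R^2$ by
\[
D(p)=\alpha(\tau(p))-2\pi m,\qquad
L(p)=\int_0^{\tau(p)}(1-q_1)\sin\alpha\cos\alpha\,dt .
\]
We call $\Delta(p)=0$ the \emph{closing equation} of type $(m,n)$, and we write
\[
Z=\{p\in Q\cap\Omega:\Delta(p)=0\}.
\]

\begin{remark}\label{rmk:return}
Let $p=(a,b)\in Q\cap\Omega$ satisfy $D(p)=0$. Then, at time $\tau(p)$, its orbit is
again at the center of the well, at a point $p'=(ae^{L(p)},b')\in Q$ with $h(p')=h(p)$.
On $Q$ the function $h$ is strictly increasing in $b$. Thus, if $p\in Z$, then $p'=p$ and
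the orbit of $p$ is periodic with period $\tau(p)$.
\end{remark}

\section{Strategy of the proof}\label{sec:strategy}

The proof has two steps. The first one consists of two restrictions on the solutions of
the closing equation, which hold regardless of any integrability assumption. We say that
a point of $Z\cap\gamma_E$ is \emph{simple} if the derivative of $\Delta$ along
$\gamma_E$ does not vanish there.

\begin{theorem}\label{thm:parity}
The closing equation has the following properties.
\begin{enumerate}
\item Let $E_*\in(0,E_0)$ satisfy $\rho(E_*)=m/n$, and let $p_*=(0,\sqrt{2E_*})$. Near
$p_*$, the set $\{D=0\}$ is the graph $b=B(a)$ of an analytic function, and
$L(a,B(a))\neq0$ for all small enough $a>0$.
\item There is an at most countable set $\EE$ with the following property. Let
$E\in(0,1/6)\setminus\EE$, and let $m>n\ge 1$ be such that $m/n<\rho$ on $[E,1/6)$. If
$Z\cap\gamma_E$ consists of finitely many points, all of them simple, then their number
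is even.
\end{enumerate}
\end{theorem}

We prove this theorem in Section~\ref{sec:parity}. Its first item says that no family of
tori of periodic orbits is born from the rectilinear orbit at the resonance $m/n$. The
statement is local, but its proof uses all the energies up to $5$.

The second step, which is carried out in Section~\ref{sec:forced}, describes what a first
integral would imply.

\begin{theorem}\label{thm:forced}
First integrals have the following consequences.
\begin{enumerate}
\item Let $F$ be a first integral for which one of the two items of
Theorem~\ref{thm:local} fails. Then there are arbitrarily small $E_*>0$, with
$\rho(E_*)$ rational, such that $F(p)\ne F(p')$ whenever $p\neq p'$ are interior points
of $Q$ which have the same energy and are close enough to $(0,\sqrt{2E_*})$.
\item Let $E\in(0,1/6)$, and assume that $S_E$ carries a nonconstant real-analytic first
integral. Then there are $m>n\ge1$ such that $m/n<\rho$ on $[E,1/6)$ and
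$Z\cap\gamma_E$ consists of an odd number of points, all of them simple.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorems~\ref{thm:local} and~\ref{thm:levels}]
Theorem~\ref{thm:levels} follows from the second items of the two theorems above.

Assume that Theorem~\ref{thm:local} fails for $F$. Take $E_*<E_0$ as in the first item of
Theorem~\ref{thm:forced}, so small that $S_{E_*}$ lies in the domain of $F$. Let
$p=(a,B(a))$ be as in Theorem~\ref{thm:parity}, with $a>0$ small. By
Remark~\ref{rmk:return}, the orbit of $p$ contains the point $p'=(ae^{L(p)},b')$, which
is different from $p$. Both points are interior to $Q$, have the same energy, and tend to
$p_*$ as $a\to0$. Hence $F(p)\ne F(p')$, which is impossible for two points of the same
orbit.
\end{proof}

\section{The solutions of the closing equation}\label{sec:parity}

In this section we prove Theorem~\ref{thm:parity}. The integers $m>n\geq 1$ are fixed,
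and we proceed as follows.
\begin{itemize}
\item In Section~\ref{sub:boundary} we locate the points of $Z$ on the edges of $Q$, and
we show that $Z$ is bounded.
\item In Section~\ref{sub:compact} we split $Z$ into compact pieces.
\item In Section~\ref{sub:sign} we attach a sign function to each piece, and we use it to
conclude.
\end{itemize}

\subsection{The edges of the quadrant and the large energies}\label{sub:boundary}

\begin{lemma}\label{lem:edges}
If $p=(a,b)\in Z\cap\partial Q$, then $a=0$, $0<h(p)<1/6$, $\rho(h(p))=m/n$ and
$\tau(p)=nT(h(p))$.
\end{lemma}

\begin{proof}
Write $E=h(p)$. For $p=0$ one has $\alpha=\beta=t$, so that $D=2\pi(n-m)\neq0$.

Let $a=0$ and $b>0$. Then $v$ solves \eqref{eq:rect} with $\dot v(0)>0$. If $E\ge1/6$,
then $v>0$ for all $t>0$, so $\beta<\pi$ and $p\notin\Omega$. If $E<1/6$, then
$\tau=nT(E)$, and $D=0$ gives $\rho(E)=m/n$.

Let $a>0$ and $b=0$. Then $-u$ solves \eqref{eq:rect} with negative initial velocity. If
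$E\geq1/6$, then $u$ has only one zero for $t>0$, so $\alpha<2\pi$ and $D\neq0$. If
$E<1/6$, then $D=0$ gives $\tau=mT(E)$. Since $\beta(\tau)=2\pi n$, we obtain
$\rho(E)=n/m<1$. This contradicts Proposition~\ref{prop:rho}.
\end{proof}

\begin{lemma}\label{lem:escape}
If $p\in Q$ and $h(p)\ge5$, then the orbit of $p$ is not periodic. In particular,
$Z\subset\{h<5\}$.
\end{lemma}

\begin{proof}
The transformation $(u,v)(t)\mapsto(-v,-u)(-t)$ exchanges the orbits of $(a,b)$ and
$(b,a)$. Hence we can assume that $b\ge a$. Let $c=\dot y(0)=b+a/2$. Then
\[
0\le\dot x(0)=\frac{\sqrt3\,a}{2}\le\frac{c}{\sqrt3},\qquad
c^2\ge\frac32h(p)\ge\frac{15}{2}.
\]
Let $[0,t_0)$ be the maximal interval on which the solution exists and $\dot y>3c/4$. On
this interval $y\ge3ct/4$, and $q_1=1+2y\geq1$ is increasing.

We claim that $|x(t)|\le\dot x(0)t$ on $[0,t_0)$. This is clear if $\dot x(0)=0$.
Otherwise, it holds by concavity up to the first zero $t_1$ of $\dot x$, if there is one.
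For $t\geq t_1$ we use Sonin's identity
\[
\frac{d}{dt}\Big(x^2+\frac{\dot x^2}{q_1}\Big)=-\frac{\dot q_1\dot x^2}{q_1^2}\le0,
\]
which gives $|x(t)|\le x(t_1)\le\dot x(0)t_1$. This proves the claim.

Therefore $x^2\le c^2t^2/3\le16y^2/27$, and $\ddot y=y^2-y-x^2\ge y^2/3-y$. Multiplying
by $2\dot y$ and integrating,
\[
\dot y^2\ge c^2+\frac29y^3-y^2\ge c^2-3\ge\frac35c^2 .
\]
Since $3/5>9/16$, the velocity $\dot y$ cannot reach the value $3c/4$. Thus $y$ increases
for as long as the solution exists.
\end{proof}

\subsection{Compactness}\label{sub:compact}

Let $p\in Z$. Since $\dot w(0)=a+b>0$ and $w$ solves the linear equation in
\eqref{eq:hill}, all the zeros of $w$ are simple. Their number on the circle
$\R/\tau(p)\Z$ is therefore an even integer $2k$, which is locally constant on $Z$. We
denote by $Z_k$ the part of $Z$ which corresponds to a given $k$. It is open and closed
in $Z$.

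\begin{lemma}\label{lem:compact}
Each set $Z_k$ is compact.
\end{lemma}

\begin{proof}
We first bound $\tau$ on $Z_k$. For the points of $\partial Q$ we use
Lemma~\ref{lem:edges}, together with the fact that the solutions of $\rho(E)=m/n$ stay
away from $1/6$.

Let $p\in Z_k$ be interior to $Q$. Then $u$, $v$ and $w$ have, respectively, $2m$, $2n$
and $2k$ zeros in $[0,\tau)$. Let $J$ be an open interval, of length $\ell$, on which
none of them vanishes. For a smooth function $\phi$ with compact support in $J$, an
integration by parts gives
\[
\int_J(\dot\phi^2-q_1\phi^2)\,dt=\int_Ju^2\Big(\frac{d}{dt}\frac{\phi}{u}\Big)^2dt\ge0 .
\]
The same holds for $q_2$ and $q_3$. Adding the three inequalities and using
\eqref{eq:sum}, we obtain $\int_J\dot\phi^2\ge\int_J\phi^2$ for all such $\phi$. This
means that $\ell\le\pi$. Hence
\begin{equation}\label{eq:period}
\tau(p)\le2\pi(m+n+k).
\end{equation}

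Next we bound the orbits. Write $z=(x,y)$ and $V=|z|^2/2+V_3$, and denote by $\av{\cdot}$
the average over a period. Multiplying the equations of motion by $z$ gives
$\av{|\dot z|^2}=\av{|z|^2}+3\av{V_3}$, and thus
\[
6h(p)=5\av{|\dot z|^2}+\av{|z|^2}.
\]
Since $h(p)<5$ and $z(0)=0$, it follows that $|z(t)|\le\sqrt6\,\tau(p)$ for all $t$.
Conservation of energy then bounds $\dot z$.

Finally, any sequence in $Z_k$ has a subsequence such that $p_j\to p\in Q$ and
$\tau(p_j)\to\tau_\infty$. By the uniform bounds, the orbit of $p$ exists for all time.
By continuity, it satisfies $\beta(\tau_\infty)=2\pi n$. Therefore $p\in\Omega$,
$\Delta(p)=0$ and $p\in Z_k$.
\end{proof}

\begin{remark}
The bound \eqref{eq:period} is what distinguishes \eqref{def:H} from the integrable
system formed by two uncoupled copies of \eqref{eq:rect}. In that system the families of
resonant tori exist, and their periods tend to infinity as they approach the critical
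energy $1/3$.
\end{remark}

\subsection{The sign function}\label{sub:sign}

Fix $k$. The set of points of $Z_k$ at which the germ of $\Delta$ is zero is open in $Q$.
It is also closed, by Lemma~\ref{lem:compact} and the identity theorem. Since
$Z_k\neq Q$, it is empty. In particular, $Z_k$ is nowhere dense in $Q$.

We use two consequences of the Weierstrass preparation theorem (see \cite{Rui93}): the
germs of real-analytic functions at a point of $\R^2$ form a unique factorization domain,
and two coprime germs have no common zero in a punctured neighborhood of the point. For
$p\in Z_k$, let $g_p$ be a greatest common divisor of the germs of $D$ and $L$ at $p$. On
a small disc $U_p$ centered at $p$ we have
\begin{equation}\label{eq:factor}
\Delta=g_p\,\Theta_p,\qquad \Theta_p\neq0\ \text{ on }U_p\setminus\{p\},\qquad
Z\cap U_p\subset Z_k,
\end{equation}
where $\Theta_p:U_p\to\R^2$ is analytic. Consequently, $g_p$ is a greatest common divisor
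of $D$ and $L$ at every point of $U_p$.

We call $p\in Z_k$ \emph{exceptional} if $\Theta_p(p)=0$. No point of $U_p$ other than
$p$ can be exceptional. Hence, by compactness, $Z_k$ has finitely many exceptional
points.

\begin{lemma}\label{lem:sign}
There is a locally constant function $\sigma_k:Q\setminus Z_k\to\{-1,1\}$ such that, for
every $p\in Z_k$, the product $\sigma_k\operatorname{sign}g_p$ is constant on
$(U_p\cap Q)\setminus Z_k$.
\end{lemma}

\begin{proof}
For $p\in Q\setminus Z_k$, set $g_p=1$ on a disc $U_p$ around $p$ which does not meet
$Z_k$. For any $p,p'\in Q$, the quotient $g_p/g_{p'}$ extends to a continuous function
without zeros on $U_p\cap U_{p'}\cap Q$. Indeed, outside $Z_k$ neither function vanishes,
and at a point of $Z_k$ both are greatest common divisors of $D$ and $L$. The signs of
these quotients are the transition functions of a two-sheeted covering of $Q$. As $Q$ is
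simply connected, the covering is trivial. Thus there are constants
$\varepsilon_p=\pm1$ such that the functions $\varepsilon_p\operatorname{sign}g_p$ agree
on the overlaps. They define $\sigma_k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:parity}]
We start with the first item. For $E$ near $E_*$ we have $1<\rho(E)<3/2$. Hence $M_E$ is
elliptic, and it is conjugate to a rotation by a matrix which depends analytically on
$E$. In terms of angles, the period map of $\alpha$ is
$\alpha\mapsto\psi_E(\psi_E^{-1}(\alpha)+2\pi\rho(E))$, where $\psi_E$ is an analytic
family of diffeomorphisms of $\R$ which commute with the translation by $2\pi$. Therefore
\[
D(0,\sqrt{2E})=\psi_E\Big(\psi_E^{-1}(0)+2\pi\big(n\rho(E)-m\big)\Big).
\]
Since $\rho'(E_*)>0$, we get $D(p_*)=0$ and $\partial_bD(p_*)\ne0$. The implicit function
theorem provides $B$.

By analyticity, it remains to exclude that $L(a,B(a))$ vanishes identically. If it does,
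then $p_*\in Z_k$ for some $k$, and $D$ divides $L$ at $p_*$. We can then take
$g_{p_*}=D$, so that $\sigma_k$ changes sign at $p_*$ along the edge $\{a=0\}$. On the
other hand, the set
\[
(\partial Q\setminus\{p_*\})\cup\{p\in Q:h(p)\ge5\}
\]
is connected. By Proposition~\ref{prop:rho} and Lemmas~\ref{lem:edges}
and~\ref{lem:escape}, it does not meet $Z$. Hence $\sigma_k$ is constant on it, which is
a contradiction.

For the second item, let $\EE$ be the set of the energies of all the exceptional points,
for all $m$, $n$ and $k$. It is at most countable. Let $E$, $m$ and $n$ be as in the
statement. The set
\[
\{p\in Q: b=0\}\cup\{p\in Q:h(p)\ge5\}\cup\{p\in Q: a=0,\ h(p)\ge E\}
\]
is connected, does not meet $Z$, and contains both ends of $\gamma_E$. Hence each
$\sigma_k$ takes the same value at the two ends. At a point $p\in Z_k\cap\gamma_E$ we
have $\Theta_p(p)\ne0$, because $E\notin\EE$. Since $p$ is simple, \eqref{eq:factor}
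shows that the restriction of $g_p$ to $\gamma_E$ has a simple zero at $p$. Thus
$\sigma_k$ changes sign along $\gamma_E$ exactly at the points of $Z_k\cap\gamma_E$, and
their number is even. Adding over $k$ finishes the proof.
\end{proof}

\section{Consequences of a first integral}\label{sec:forced}

We now prove the two items of Theorem~\ref{thm:forced}.

\subsection{First integrals near the origin}

We can decrease $E_0$ at will, and we assume that the domain of $F$ contains $S_E$ for
all $E<E_0$. Near the rectilinear orbits in $\Pi_1$, we use $(E,u,\dot u)$ as coordinates
on the section $\{v=0,\ \dot v>0\}$. The return map $f$ preserves $E$ and fixes the axis
$\{u=\dot u=0\}$. Its linear part in $(u,\dot u)$ along the axis is $M_E$. The quadrant
$Q$ corresponds to $u=0$, $\dot u=a\geq 0$. For a function $G$ on the section, we write
$\overline G(E,a)=G(E,0,a)$.

\begin{lemma}\label{lem:flat}
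Let $J\subset(0,E_0)$ be an open interval. Let $G$ and $\lambda$ be smooth functions near
$J\times\{(0,0)\}$ such that $G\circ f=\lambda G$. If $\partial_a^j\overline G(E,0)=0$
for all $j\ge0$ and $E\in J$, then $G$ vanishes to infinite order on $J\times\{(0,0)\}$.
\end{lemma}

\begin{proof}
Otherwise, let $P_E(u,\dot u)$ be the homogeneous term of lowest degree in the Taylor
expansion of $G$ in $(u,\dot u)$ which is nonzero for some $E\in J$. Then
$P_E\circ M_E=\lambda(E,0,0)P_E$ and $P_E(0,1)=0$. If $\rho(E)$ is irrational, the images
of $(0,1)$ under the powers of $M_E$ lie on infinitely many lines through the origin, and
so $P_E=0$. Such energies are dense in $J$. Hence $P_E=0$ for all $E\in J$, a
contradiction.
\end{proof}

\begin{proof}[Proof of the first item of Theorem~\ref{thm:forced}]
It is enough to find an open interval $J\subset(0,E_0)$, an integer $j\neq0$ and a
continuous function $c$ without zeros on $J$ such that
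\begin{equation}\label{eq:monotone}
\partial_a\overline F(E,a)=a^{j-1}\big(c(E)+O(a)\big)\qquad\text{as }a\to0^+,
\end{equation}
locally uniformly in $E\in J$. Indeed, since $\rho'>0$, there is $E_*\in J$ with
$\rho(E_*)$ rational. By \eqref{eq:monotone}, $\overline F(E,\cdot)$ is strictly monotone
on an interval $(0,a_0)$ which does not depend on $E$ near $E_*$. We assume that
\eqref{eq:monotone} never holds, and we show that $F$ satisfies the conclusions of
Theorem~\ref{thm:local}.

\emph{The smooth case.} All the functions $\partial_a^j\overline F(\cdot,0)$ with $j\ge1$
vanish on $(0,E_0)$, since the first one which did not would give \eqref{eq:monotone}.
Hence Lemma~\ref{lem:flat} applies, with $\lambda=1$, to the first integral
$G=F-\overline F(H,0)$. As $G$ is constant along the flow, it vanishes to infinite order
at the points of the axis also as a function on $\R^4$. The same is then true for
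$dF\wedge dH=dG\wedge dH$. These points accumulate at the origin, so the Taylor series
$\widehat F$ of $F$ satisfies $d\widehat F\wedge dH=0$.

Let $P$ be the nonconstant homogeneous term of lowest degree of $\widehat F$. Then
$dP\wedge dH_2=0$, that is, $P$ is constant on the spheres centered at the origin. Thus
$P=CH_2^l$ for some $C$ and $l$. We subtract $CH^l$ from $\widehat F$ and repeat the
argument. By induction, $\widehat F$ is a power series in $H$.

\emph{The meromorphic case.} Write $F=F_1/F_2$, where $F_1$ and $F_2$ are nonzero coprime
analytic germs, and let $X$ be the Hamiltonian vector field. The identity
$F_2\,XF_1=F_1\,XF_2$ implies that $XF_i=\kappa F_i$ for $i=1,2$, with the same analytic
germ $\kappa$. After decreasing $E_0$, we therefore have $F_i\circ f=\lambda F_i$ with
$\lambda>0$ analytic. Note that an analytic solution of $XG=\kappa G$ which vanishes on
an open subset of the section vanishes on an open subset of $\R^4$.

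By Lemma~\ref{lem:flat}, some function $\partial_a^l\overline F_2(\cdot,0)$ is not
identically zero. Take the least such $l$, and an interval $J$ on which this function has
no zeros. For $E\in J$ and small $a\neq0$ we have $\overline F_2\neq0$ and a convergent
expansion
\[
\overline F(E,a)=\sum_{j\ge-l}c_j(E)a^j
\]
with analytic coefficients. Since \eqref{eq:monotone} never holds, $c_j\equiv0$ for all
$j\ne0$. Then Lemma~\ref{lem:flat} applies to $G=F_1-c_0(H)F_2$. Hence $F=c_0(H)$ on an
open set, and $dF\wedge dH\equiv0$ by analytic continuation.
\end{proof}

\subsection{First integrals on an energy level}

Fix $E\in(0,1/6)$ and a nonconstant real-analytic first integral $F$ on $S_E$. Let $\Ann$
be the set of the points $(r,\alpha,s,\beta)$, with angles modulo $2\pi$, which lie over
$S_E$ and satisfy $\beta=0$, $r\ge0$ and $s\geq 0$. Since $S_E$ is transversal to the
rays from the origin, $\Ann$ is a closed annulus with analytic coordinates
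\[
(\varphi,\alpha)\in[0,\pi/2]\times\R/2\pi\Z,\qquad \tan\varphi=r/s,
\]
which extend across the boundary. The arc $\gamma_E$ is the segment $\{\alpha=0\}$.

On $S_E$ we have $q_2>0$, and thus $\dot\beta>0$. Therefore the flow \eqref{eq:polar}
defines a return map $f:\Ann\to\Ann$. It is an analytic diffeomorphism which preserves
each boundary circle. In the interior it is an ordinary Poincar\'e map, and it preserves
the area form induced by the symplectic form. The function $F$ is analytic, nonconstant
and $f$-invariant on $\Ann$, and it is constant on each boundary circle.

Let $A_N(z)$ be the increment of $\alpha$ along the orbit of $z\in\Ann$ during $N$
returns. It is continuous in $z$, and $A_{N+N'}=A_N+A_{N'}\circ f^N$. We set
\[
R(z)=\lim_{N\to\infty}\frac{A_N(z)}{2\pi N}.
\]
On the boundary circles, which correspond to the rectilinear orbits in $\Pi_1$ and
$\Pi_2$,
\begin{equation}\label{eq:boundaryR}
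R=\rho(E)\ \text{ on }\{r=0\},\qquad R=1/\rho(E)\ \text{ on }\{s=0\}.
\end{equation}

We need two standard facts on semianalytic sets (see \cite{BM88}). First, $F$ has
finitely many critical values on $\Ann$. Second, each level set of $F$ is a compact
semianalytic set of dimension at most one, and so it is a finite topological graph,
possibly with isolated vertices.

\begin{lemma}\label{lem:R}
The limit $R$ exists everywhere and is continuous on $\Ann$. It is constant on each
connected component of a level set of $F$, and on each closed disc bounded by such a
component.
\end{lemma}

\begin{proof}
Let $K$ be one of these components or discs. Since $f$ permutes the finitely many
components of a level set, $f^j(K)=K$ for some $j\ge1$. We claim that there are constants
$R_K$ and $C$ such that
\begin{equation}\label{eq:bounded}
|A_N-2\pi NR_K|\le C\quad\text{on }K,\text{ for all }N\geq1 .
\end{equation}
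It suffices to consider multiples $N$ of $j$. There are three cases.

If $K$ is a point, a contractible circle or a disc, then $\alpha$ has a continuous real
determination on $K$. The function $A_j-(\alpha\circ f^j-\alpha)$ is continuous and takes
values in $2\pi\Z$. Hence it is constant, and \eqref{eq:bounded} follows.

If $K$ is a noncontractible circle, then $f^j$ restricts to an orientation preserving
homeomorphism of $K$, and \eqref{eq:bounded} is Poincar\'e's estimate for its rotation
number.

In the remaining case $K$ is a connected graph which has endpoints or branch points. We
take these as its vertices. Replacing $j$ by a multiple, we can assume that $f^j$ fixes
every vertex and preserves every oriented edge. Let $\delta(z)$ be the variation of
$\alpha$ from $z$ to $f^j(z)$ along the edge which contains them, with $\delta=0$ at the
vertices. Then $A_j-\delta$ is continuous and takes values in $2\pi\Z$, so it is
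constant. A sum of values of $\delta$ along an orbit segment of $f^j$ is the variation of
$\alpha$ between two points of the same edge, which is bounded. This proves
\eqref{eq:bounded}.

It remains to prove the continuity of $R$ at the points of a component $K$. Let
$W_\varepsilon$ be the connected component of $\{|F-F(K)|\le\varepsilon\}$ which contains
$K$. These sets are compact $f^j$-invariant neighborhoods of $K$. Their intersection over
$\varepsilon>0$ is connected and lies in a level set, so it equals $K$. Given a multiple
$N$ of $j$, we thus have $|A_N-2\pi NR_K|\le C+1$ on $W_\varepsilon$ for small
$\varepsilon$. By invariance, $|R-R_K|\le(C+1)/(2\pi N)$ on $W_\varepsilon$. Since $N$ is
arbitrarily large, the lemma follows.
\end{proof}

\begin{proof}[Proof of the second item of Theorem~\ref{thm:forced}]
Call a level set of $F$ singular if it contains a critical point or a boundary circle.
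By Lemma~\ref{lem:R}, the values of $R$ on the singular levels form a finite set
$\mathcal R$. Every other level is a finite union of analytic circles in the interior of
$\Ann$. If one of these circles is contractible, it bounds a disc which contains a
critical point of $F$, and so its value of $R$ belongs to $\mathcal R$ too.

Consequently, every point with $R\notin\mathcal R$ lies on a noncontractible circle of a
nonsingular level. The map $f$ preserves the order of the noncontractible circles of a
level, and hence it preserves each of them. It also commutes with the Hamiltonian flow of
$F$ with respect to the invariant area form. Let $\vartheta$ be the time of this flow,
measured from an analytic transversal, normalized to have period $2\pi$ and oriented as
$\alpha$. Then $(F,\vartheta)$ are analytic coordinates near the circle, $R$ is an
analytic function of $F$ there, and the lift of $f$ determined by $A_1$ is
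\begin{equation}\label{eq:twist}
(F,\vartheta)\longmapsto\big(F,\ \vartheta+2\pi R(F)\big).
\end{equation}

By Proposition~\ref{prop:rho}, the minimum $\rho_-$ of $\rho$ on $[E,1/6)$ is larger than
$1$. Choose a nontrivial compact interval $J\subset(1,\rho_-)\setminus\mathcal R$. The
restriction of $R$ to $\gamma_E$ is analytic near the compact set
$R^{-1}(J)\cap\gamma_E$, so it has finitely many critical values in $J$. Let $m/n\in J$
be a rational number which is not one of them. By \eqref{eq:boundaryR}, the continuous
function $R-m/n$ has opposite signs at the two ends of $\gamma_E$. Hence it has an odd
number of zeros on $\gamma_E$.

These zeros are exactly the points of $Z\cap\gamma_E$. Indeed, the ends of $\gamma_E$ do
not belong to $Z$, by Lemma~\ref{lem:edges}. Any other point $p\in\gamma_E$ belongs to
$Z$ if and only if $f^n(p)=p$ and $A_n(p)=2\pi m$. This implies $R(p)=m/n$, and the
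converse follows from \eqref{eq:twist}.

Finally, let $p\in Z\cap\gamma_E$, and let $\xi\ne0$ be tangent to $\gamma_E$ at $p$.
Since $\partial_sH=b+a/2>0$ at $p$, the functions $(r,\alpha)$ are coordinates on $\Ann$
near $p$. In them, $f^n$ maps the point $(a,0)$ of $\gamma_E$ to $(ae^L,D)$. If $p$ were
not simple, we would have $df^n(\xi)=\xi$. However, \eqref{eq:twist} gives
$df^n(\xi)=\xi+2\pi n\,dR(\xi)\,\partial_\vartheta$, and $dR(\xi)\neq0$ by the choice of
$m/n$.
\end{proof}

\appendix
\section{The rotation number of the rectilinear orbits}\label{app:rotation}

Here we prove Proposition~\ref{prop:rho}. We rely on the following part of the
oscillation theory of Hill's equation (see \cite[Chapter 2]{MW66}). Let $q$ be continuous
and $T$-periodic, and let $\lambda_0<\lambda_1\le\lambda_2<\dots$ be the eigenvalues of
$-d^2/dt^2-q$ on $T$-periodic functions. Then the rotation number of
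$\ddot\xi+(\lambda+q)\xi=0$ is a nondecreasing function of $\lambda$, and it equals $1$
exactly for $\lambda\in[\lambda_1,\lambda_2]$.

\paragraph{The inequality $\rho>1$.}
We must show that $\lambda_2<0$ for $q=1+2y$. By the min-max principle, it suffices to
find a three-dimensional space of $T$-periodic functions on which the quadratic form
\[
\mathcal N(\phi)=\av{\phi\,\mathcal L\phi},\qquad
\mathcal L\phi=\ddot\phi+(1+2y)\phi,
\]
is positive definite.

Let $U(y)=y^2/2-y^3/3$, and let $y_-<0<y_+$ be the turning points of the orbit. Since
$U(\eta)<U(-\eta)$ for $\eta>0$, we have $y_++y_->0$. We choose the origin of time so
that $y(0)=y_+$. Then $y$ is even and decreases on $[0,T/2]$. We split $y=e+o$, where
\[
e(t)=\frac{y(t)+y(t+T/2)}{2},\qquad o(t)=\frac{y(t)-y(t+T/2)}{2}.
\]
Both functions are even and positive at $t=0$.

We claim that $e\ge0$. Since $e$ is even and $T/2$-periodic, it is enough to consider
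$0\le t\le T/4$. As $\ddot y+y\ge0$, the variation of constants formula gives
\[
y(t)\ge y_+\cos t,\qquad y(T/2\pm t)\ge y_-\cos t\qquad\text{for }0\le t\le\pi .
\]
For $t\le\pi/2$ we obtain $2e(t)\ge(y_++y_-)\cos t\ge0$. For $\pi/2\le t\le T/4$,
monotonicity gives $y(t)\ge y(T/2-t)\ge y(T/2-\pi/2)\ge0$. Since $y(T/2+t)=y(T/2-t)$, the
claim follows. In particular, $\av{o^2e}>0$ and $\av{e^3}>0$.

Equation \eqref{eq:rect} splits as $\ddot o+o=2oe$ and $\ddot e+e=o^2+e^2$. Hence
\[
\mathcal Lo=2o^2+4oe,\qquad \mathcal Le=o^2+2oe+3e^2,\qquad \mathcal L\dot y=4y\dot y .
\]
The monomials of odd degree in $o$ have zero average. Moreover, the odd function $\dot y$
is $\mathcal N$-orthogonal to the even functions. Therefore
\[
\mathcal N(c_1o+c_2e+c_3\dot y)
=(2c_1+c_2)^2\av{o^2e}+3c_2^2\av{e^3}+4c_3^2\av{y\dot y^2}.
\]
Using $U(\eta)<U(-\eta)$ once more,
\[
\av{y\dot y^2}=\frac2T\int_{y_-}^{y_+}\eta\sqrt{2(E-U(\eta))}\,d\eta>0 .
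\]
Thus the form is positive definite in $(c_1,c_2,c_3)$, and $\rho(E)>1$.

\paragraph{The limit $E\to1/6$.}
Along the rectilinear orbit we have $\dot\alpha>0$, and $\dot\alpha\ge1$ whenever
$y\ge0$. As $E\to1/6$, the orbit approaches the equilibrium $y=1$, so the time per period
which it spends in $\{y\ge0\}$ tends to infinity. Hence $\rho(E)\to\infty$.

\paragraph{Small energies.}
Let $b=\sqrt{2E}$. The period $T$ is the time at which $\beta=2\pi$ on the orbit of
$(0,b)$, so it is analytic in $b$ at $b=0$. The same is then true for
$\operatorname{tr}M_E$. For $b=0$ we have $\alpha=\beta=t$, and thus $\rho(E)\to1$ as
$E\to0$. For small $b>0$ it follows that $1<\rho<3/2$ and
\[
\operatorname{tr}M_E=2\cos2\pi\rho(E)<2,
\]
whereas the trace equals $2$ at $b=0$. By analyticity, the trace has negative derivative
for all small $b>0$. Hence $\rho$ is analytic, $\rho<3/2$ and $\rho'>0$ on some interval
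$(0,E_1]$. By the two previous paragraphs, the minimum of $\rho$ on $[E_1,1/6)$ is larger
than $1$. It remains to take $E_0<E_1$ such that $\rho(E_0)$ is below this minimum. \qed

\begin{thebibliography}{AMS23}
\addcontentsline{toc}{section}{References}

\bibitem[AMS23]{AMS23} M.-C. Arnaud, J. E. Massetti and A. Sorrentino. On the fragility
of periodic tori for families of symplectic twist maps. \emph{Adv. Math.} 429 (2023).
arXiv:2202.00313.

\bibitem[AZ01]{AZ01} G. Arioli and P. Zgliczy\'nski. Symbolic dynamics for the
H\'enon--Heiles Hamiltonian on the critical level. \emph{J. Differential Equations} 171
(2001), 173--202.

\bibitem[AZ03]{AZ03} G. Arioli and P. Zgliczy\'nski. The H\'enon--Heiles Hamiltonian near
the critical energy level: some rigorous results. \emph{Nonlinearity} 16 (2003),
1833--1852.

\bibitem[Ber21]{Ber21} P. Berger. Coexistence of chaotic and elliptic behaviors among
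analytic, symplectic diffeomorphisms of any surface. arXiv:2105.08354.

\bibitem[BM88]{BM88} E. Bierstone and P. D. Milman. Semianalytic and subanalytic sets.
\emph{Publ. Math. IH\'ES} 67 (1988), 5--42.

\bibitem[Con60]{Con60} G. Contopoulos. A third integral of motion in a galaxy.
\emph{Z. Astrophys.} 49 (1960), 273--291.

\bibitem[CPR79]{CPR79} R. C. Churchill, G. Pecelli and D. L. Rod. A survey of the
H\'enon--Heiles Hamiltonian with applications to related examples. \emph{Lecture Notes in
Physics} 93, Springer, 1979, 76--136.

\bibitem[FS24]{FS24} C. Fierobe and A. Sorrentino. On the existence of periodic invariant
curves for analytic families of twist maps and billiards. arXiv:2407.17090.

\bibitem[GR94]{GR94} C. Grotta Ragazzo. Nonintegrability of some Hamiltonian systems,
scattering and analytic continuation. \emph{Comm. Math. Phys.} 166 (1994), 255--277.

\bibitem[Gus66]{Gus66} F. G. Gustavson. On constructing formal integrals of a Hamiltonian
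system near an equilibrium point. \emph{Astron. J.} 71 (1966), 670--686.

\bibitem[HH64]{HH64} M. H\'enon and C. Heiles. The applicability of the third integral of
motion: some numerical experiments. \emph{Astron. J.} 69 (1964), 73--79.

\bibitem[Ito85]{Ito85} H. Ito. Non-integrability of H\'enon--Heiles system and a theorem
of Ziglin. \emph{Kodai Math. J.} 8 (1985), 120--138.

\bibitem[Kri22]{Kri22} R. Krikorian. On the divergence of Birkhoff normal forms.
\emph{Publ. Math. IH\'ES} 135 (2022), 1--181.

\bibitem[LJ11]{LJ11} J. Llibre and L. Jim\'enez-Lara. Periodic orbits and
non-integrability of H\'enon--Heiles systems. \emph{J. Phys. A} 44 (2011), 205103.

\bibitem[Mor99]{Mor99} J. J. Morales-Ruiz. \emph{Differential Galois Theory and
Non-Integrability of Hamiltonian Systems}. Birkh\"auser, 1999.

\bibitem[MW66]{MW66} W. Magnus and S. Winkler. \emph{Hill's Equation}. Interscience,
1966.

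\bibitem[PM03]{PM03} R. P\'erez-Marco. Convergence or generic divergence of the Birkhoff
normal form. \emph{Ann. of Math.} 157 (2003), 557--574.

\bibitem[Poi92]{Poi92} H. Poincar\'e. \emph{Les m\'ethodes nouvelles de la m\'ecanique
c\'eleste}, Tome I. Gauthier-Villars, 1892.

\bibitem[Rui93]{Rui93} J. M. Ruiz. \emph{The Basic Theory of Power Series}. Vieweg, 1993.

\bibitem[Sie54]{Sie54} C. L. Siegel. \"Uber die Existenz einer Normalform analytischer
Hamiltonscher Differentialgleichungen in der N\"ahe einer Gleichgewichtsl\"osung.
\emph{Math. Ann.} 128 (1954), 144--170.

\bibitem[Sim80]{Sim80} C. Sim\'o. Integrability: a difficult analytical problem.
\emph{Publ. Sec. Mat. Univ. Aut\`onoma Barcelona} 22 (1980).

\bibitem[Sul71]{Sul71} D. Sullivan. Combinatorial invariants of analytic spaces.
\emph{Lecture Notes in Mathematics} 192, Springer, 1971, 165--168.

\bibitem[Zig83]{Zig83} S. L. Ziglin. Branching of solutions and the nonexistence of first
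integrals in Hamiltonian mechanics. II. \emph{Funct. Anal. Appl.} 17 (1983), 6--17.

\bibitem[Zig97]{Zig97} S. L. Ziglin. The absence of an additional real-analytic first
integral in some problems of dynamics. \emph{Funct. Anal. Appl.} 31 (1997), 3--9.

\end{thebibliography}

\end{document}
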